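# Lozenge Glauber dynamics mixes in time $N^2\,\mathrm{polylog}\,N$ on every simply connected domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the single-flip Glauber dynamics on lozenge tilings of any simply connected domain of diameter $N$ mixes in time $O(N^2\log^5N)$, with a universal constant. For the regular hexagon of side $N$ we prove
$$(\tfrac16-o(1))N^2\log N\le t_{\rm mix}\le CN^2\log^4N .$$
This improves both bounds in the theorem $\kappa N^2\le t_{\rm mix}\le C_\delta N^{2+\delta}$ of Aggarwal and Toninelli. The proof uses correlation inequalities and needs no information about limit shapes.

## 1. Introduction

Let $\mathcal D$ be a tileable domain of the unit triangular lattice, bounded by a simple closed lattice path. The *Glauber dynamics* on its lozenge tilings performs each available flip (a rotation of three lozenges around a vertex) at rate $1$. We also allow a *floor* and a *ceiling*: given two tilings with ordered height functions, we suppress all flips that leave the interval between them.

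The uniform measure $\pi$ is reversible. Let $\Delta(t)$ be the total variation distance from $\pi$ at time $t$, maximized over initial states. Let $t_{\rm mix}=\inf\{t:\Delta(t)\le1/4\}$, and let $t_{\rm rel}$ be the inverse spectral gap.

### Previous results

For domains of diameter $N$, the conjectured order of $t_{\rm mix}$ is $N^2\log N$ (see [CMT]). Luby, Randall and Sinclair [LRS] proved polynomial mixing for a non-local chain with "tower moves". Wilson [W] showed that this chain mixes in time of order $N^2\log N$ on the hexagon. Randall and Tetali [RT] obtained a polynomial bound for single flips. To my knowledge, the best bounds for single flips are the following.

| Domain | Upper bound on $t_{\rm mix}$ | Source |
|---|---|---|
| arbitrary | $O(N^4\log^2N)$ | Caputo, Martinelli, Simenhaus, Toninelli [CMST]; see also [CMT, LT] |
| nearly planar boundary height | $N^2\log^{12}N$ | Caputo, Martinelli, Toninelli [CMT], who remark that $12$ can be lowered to $6$ |
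| limit shape without frozen regions | $N^{2+o(1)}$ | Laslier, Toninelli [LT] |
| regular hexagon | $N^{2+o(1)}$ | Aggarwal, Toninelli [AT] |

The lower bounds in [LT] and [AT] are of order $N^2$.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. For every $N\ge2$, every domain $\mathcal D$ as above of diameter at most $N$, and every floor and ceiling,
$$t_{\rm mix}\le CN^2\log^5N,\qquad t_{\rm rel}\le CN^2\log^4N .$$

**Theorem 2.** Consider the hexagon with sides $a_1,a_2,a_3\le N$, where $N\ge 2$, with no additional floor or ceiling.

(a) With an absolute constant $C$, we have $t_{\rm mix}\le CN^2\log^4N$ and $t_{\rm rel}\le CN^2\log^3N$.

(b) If $a_1,a_2,a_3\ge\varepsilon N$ for a fixed $\varepsilon>0$, then as $N\to\infty$,
$$t_{\rm mix}\ge\left(\tfrac16-o(1)\right)\min(a_1a_2,a_2a_3,a_3a_1)\,\log N .$$

Theorem 1 gives the conjectured exponent $2$ for all simply connected domains, whatever their frozen regions or boundary roughness. Theorem 2(b) is a lower bound of the conjectured order. We do not prove the conjectured upper bound $O(N^2\log N)$: on the regular hexagon our two bounds differ by a factor of order $\log^3N$.

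### Method

In [AT] the dynamics is bounded by the limit shapes of volume-tilted measures. We keep the idea of a decreasing tilt, but use the tilted *measures* themselves as barriers. This reduces the problem to an equilibrium inequality for increasing functions, Proposition 7.

Wilson's computation, with exponential weights as in work on biased chains [GPR, CMT2], gives such an inequality with tower moves in place of flips. It does so in each of the three lattice directions. Towers can be long, but at each location they are likely to extend far both ways in at most one direction (Section 3). We combine the three directions by conditional expectations (Section 5). A randomly receding floor handles the extremal initial state (Section 6).

We write $A\lesssim B$ or $A=O(B)$ for bounds with absolute constants.

## 2. Regions and ideals

We call points of $\mathbb Z^3$ *cubes*, and write $e_1,e_2,e_3$ for the standard basis. For an integer $N\ge10$, a set $P\subset\mathbb Z^3$ is an *$N$-region* if $|P|\le N^3$, if $|c_d-c_{d'}|\le N$ for all $c\in P$ and all $d,d'$, and if
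$$c,\ c+e_d,\ c+e_d+e_{d'}\in P\quad\Longrightarrow\quad c+e_{d'}\in P. \tag{R}$$

A *monotone path* is a path in $P$ with steps in $\{e_1,e_2,e_3\}$. By (R), its steps can be permuted without leaving $P$. So it has at most $2N$ steps in each direction, and at most $6N+1$ cubes.

An *ideal* is a set $\sigma\subseteq P$ such that $c\in\sigma$ and $c-e_d\in P$ imply $c-e_d\in\sigma$. The ideals form a distributive lattice $\Omega=\Omega(P)$. An *edge* is a pair $(\sigma,c)$ with $c\notin\sigma$ such that $\sigma$ and $\sigma+c:=\sigma\cup\{c\}$ are both ideals. Put
$$\nabla f(\sigma,c)=f(\sigma+c)-f(\sigma),\qquad V(\sigma)=|\sigma| .$$
The Glauber dynamics on $\Omega$ crosses each edge at rate $1$ in each direction. The *reflection* $P\mapsto -P$, $\sigma\mapsto-(P\setminus\sigma)$ preserves the class of $N$-regions and the dynamics, and reverses the order.

For the hexagon, tilings are plane partitions, that is, ideals of the box $\prod_d\{1,\dots,a_d\}$. In general we have the following.

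**Lemma 3.** If $\mathcal D$ has diameter at most an integer $N_0\ge2$, then its Glauber dynamics, with any floor and ceiling, is the Glauber dynamics of a $5N_0$-region.

*Proof.* Identify the triangular lattice with $\mathbb Z^3/\mathbb Z(1,1,1)$. Write $\bar c$ for the image of $c$, and put $|c|=c_1+c_2+c_3$. By Thurston's correspondence [T], tilings are the functions $h$ on the vertices of $\mathcal D$ that have prescribed boundary values, satisfy $h(\bar c)\equiv|c| \pmod 3$, and satisfy $h(v+\bar e_d)\le h(v)+1$ along every lattice edge of $\mathcal D$. A flip changes one value by $\pm3$.

Let $h^-\le h^+$ be the floor and ceiling, by default the extremal tilings. Set
$$P=\{c:\ \bar c\in\mathcal D,\ h^-(\bar c)<|c|\le h^+(\bar c)\}.$$
If $c\in P$, then $\bar c$ is an interior vertex, so
$$|c+e_d|>h^-(\bar c+\bar e_d),\qquad |c-e_d|\le h^+(\bar c-\bar e_d). \tag{1}$$
This implies (R). Applying the height inequalities around a triangle shows that if $c$ and $c+(1,1,1)$ lie in $P$, then so do $c+e_1$ and $c+e_1+e_2$. Hence the cubes over one vertex lie on a monotone path.

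For a tiling $h$ between $h^-$ and $h^+$, the set $\{c\in P:|c|\le h(\bar c)\}$ is an ideal. Conversely, an ideal $\sigma$ contains an initial segment of the cubes over each vertex, and so defines a function $h$ between $h^-$ and $h^+$. We check that $h(v-\bar e_d)\ge h(v)-1$. If $h(v)=h^-(v)$, this is inherited from $h^-$. Otherwise $h(v)=|c|$ for some $c\in\sigma$ over $v$. By (1), either $c-e_d\in P$, and then $c-e_d\in\sigma$, or $|c-e_d|\le h^-(v-\bar e_d)$. The inequality holds in both cases. So tilings correspond to ideals, and flips to edges.

If $P\neq\emptyset$, translate it to contain $0$. Then $|c_d-c_{d'}|\le2N_0$ on $P$. So $P$ lies over at most $(4N_0+1)^2$ vertices, with at most $4N_0+1$ cubes over each. ∎

### Tilted measures

In Sections 2–5, $P$ is an $N$-region, $0\le\lambda\le1/N$, $q=e^\lambda$, and $\mu(\sigma)\propto q^{|\sigma|}$ is a probability measure on $\Omega$. Covariances are taken under $\mu$. Define
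$$\mathcal I(f)=\sum_{\text{edges }(\sigma,c)}\mu(\sigma)\,\nabla f(\sigma,c).$$

We use the four functions theorem [AD]. It says that if nonnegative, finitely supported functions on a distributive lattice satisfy $g_1(x)g_2(y)\le g_3(x\vee y)g_4(x\wedge y)$ for all $x,y$, then $\sum g_1\sum g_2\le\sum g_3\sum g_4$. It implies the FKG inequality [FKG]: increasing functions are nonnegatively correlated under $\mu$ conditioned on any sublattice.

For $R\subseteq P$, let $f_R=\mu(f\mid\sigma\cap R)$. For increasing $f$ we have:

* **(F1)** $f_R$ is increasing.
* **(F2)** If $\nabla g(\sigma,c)\ge0$ on all edges with $c\notin R$, then $\operatorname{Cov}(f-f_R,g)\ge0$.

For (F1), assume $f\ge0$. Let $A$ and $A'$ be the fibres $\{\sigma\cap R=\xi\}$ and $\{\sigma\cap R=\xi'\}$, with $\xi\subseteq\xi'$. Apply the four functions theorem to $f\mu1_A$, $\mu1_{A'}$, $f\mu1_{A'}$, $\mu1_A$.

For (F2), each fibre is a sublattice on which $g$ is increasing, and $\operatorname{Cov}(f-f_R,g)$ is the mean of the conditional covariances. The case $R=\emptyset$ is the usual FKG inequality.

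### Lines

Fix a direction $d$. A *$d$-line* is a maximal run $c,c+e_d,c+2e_d,\dots$ in $P$. Suppose the line $i$ consists of cubes whose $d$-th coordinate, or *level*, lies in $(\ell_i^-,\ell_i^+]$. An ideal contains exactly those of level at most $x_i$, for some integer $x_i\in[\ell_i^-,\ell_i^+]$.

Write $i\to j$ if $c\in i$ and $c+e_{d'}\in j$ for some $c$ and some $d'\ne d$. In this case, repeated use of (R) gives $\ell_j^-\le\ell_i^-$ and $\ell_j^+\le\ell_i^+$. The common levels of $i$ and $j$ are therefore $(\ell_i^-,\ell_j^+]$, and the ideal condition on these levels is equivalent to $x_j\le x_i$. Thus
$$\Omega=\{x:\ \ell^-\le x\le\ell^+,\ \ x_j\le x_i\text{ whenever }i\to j\}. \tag{2}$$
Given the other coordinates, $x_i$ ranges over $[\alpha_i,\beta_i]$, where
$$\alpha_i=\max\big(\{\ell_i^-\}\cup\{x_j:i\to j\}\big),\qquad \beta_i=\min\big(\{\ell_i^+\}\cup\{x_j:j\to i\}\big). \tag{3}$$

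## 3. Tower lengths

Let $(\sigma,c)$ be an edge, with $c$ at level $k$ of the $d$-line $i$, so that $x_i=k-1$. Define
$$u_d=\beta_i-k,\qquad v_d=k-1-\alpha_i .$$
Thus $u_d$ is the number of cubes $c+e_d,c+2e_d,\dots$ that can be added in turn to $\sigma+c$. Likewise $v_d$ is the number of cubes $c-e_d,c-2e_d,\dots$ that can be removed in turn from $\sigma$.

The three directions constrain each other:
$$\text{if } d\ne d',\text{ then } u_d\ge1 \text{ and } v_{d'}\ge1 \text{ cannot both hold.} \tag{4}$$
Indeed, if both hold, then $w=c+e_d-e_{d'}$ lies in $P$ by (R). Adding $c+e_d$ requires $w\in\sigma$, while removing $c-e_{d'}$ requires $w\notin\sigma$.

Let $\mu_c$ be $\mu$ conditioned on the nonempty event that $(\sigma,c)$ is an edge. The next lemma is a variant of the log-concavity theorem of Daykin, Daykin and Paterson [DDP]. Chan and Pak [CP] prove results of this kind with the four functions theorem, as we do here.

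**Lemma 4.** For integers $r,s\ge0$,
$$\mu_c(u_d\ge r+s)\le\mu_c(u_d\ge r)\,\mu_c(u_d\ge s).$$
The same holds for $v_d$.

*Proof.* Let $A_r=\{x\in\Omega:x_i=k-1,\ \beta_i\ge k+r\}$, so that $\mu_c=\mu(\cdot\mid A_0)$. Let $\mathbf 1$ be the all-ones vector. Take $x\in A_{r+s}-s\mathbf 1$ and $y\in A_0$. We claim that
$$x\vee y\in A_r,\qquad x\wedge y\in A_s-s\mathbf 1 .$$

The order constraints in (2) are preserved by maxima, minima and shifts by $\mathbf 1$. Both $x\vee y$ and $(x\wedge y)+s\mathbf 1$ lie between $\ell^-$ and $\ell^+$, and both have $i$-th coordinate $k-1$. For $j\to i$, their $j$-th coordinates are at least $k+r$ and $k+s$ respectively. Finally, $\ell_i^+\ge k+r+s$. This proves the claim.

Apply the four functions theorem to the weight $q^{\sum_jx_j}$ restricted to these four sets. The factors due to the shift cancel, giving $\mu(A_{r+s})\mu(A_0)\le\mu(A_r)\mu(A_s)$.

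This argument works for every $q>0$. Reflection replaces $q$ by $1/q$ and exchanges $u_d$ and $v_d$, which gives the second statement. ∎

Define the deterministic sets
$$S_d=\{c\in P:\ \mu_c(u_d\ge1)>\tfrac12\ \text{ and }\ \mu_c(v_d\ge1)>\tfrac12\}.$$
By Lemma 4,
$$\mu_c\big(\min(u_d,v_d)\ge r\big)\le2^{-r}\qquad\text{if }c\notin S_d. \tag{5}$$
By (4) and Lemma 4,
$$\mu_c(u_d\ge r)\le2^{-r}\ \text{ and }\ \mu_c(v_d\ge r)\le2^{-r}\qquad\text{if }c\in S_{d'}\text{ for some }d'\ne d. \tag{6}$$

## 4. Tower forms

We give the definitions for $d=3$. The other directions are obtained by cyclic permutation of the coordinates.

Let $\phi:\mathbb Z\to\mathbb R$ take values in $[0,3N^2]$ at $c_1-c_2$ and at $c_1-c_2\pm1$, for all $c\in P$. Write $\phi_3(c)=\phi(c_1-c_2)$. For a $3$-line $i$ with first two coordinates $(c_1,c_2)$, set
$$\Phi_i(y)=\phi(c_1-c_2)\,q^{\,y-(c_1+c_2)/2}.$$

A *$3$-move* takes an ideal $\sigma$ to the ideal $\sigma^{i,y}$ obtained by raising $x_i$ to some $y\in(x_i,\beta_i]$. Its *tower* is $\sigma^{i,y}\setminus\sigma$, its *length* is $y-x_i$, and its *weight* is $\mu(\sigma)\Phi_i(y)$. For $S\subseteq P$, the move is *$S$-admissible* if its tower contains at most one cube of $S$. Define
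$$\mathcal T_3^S(f)=\sum_{S\text{-admissible 3-moves}}\mu(\sigma)\Phi_i(y)\big[f(\sigma^{i,y})-f(\sigma)\big],\qquad \mathcal T_3=\mathcal T_3^{\emptyset}.$$
These forms are nonnegative on increasing functions. For $S=\emptyset$ and $q=1$, the next lemma is essentially the computation of [LRS, W].

**Lemma 5.** There is a function $D_3^S$ such that $\mathcal T_3^S(f)=\operatorname{Cov}(f,D_3^S)$ for all $f$, with the following property. On every edge $(\sigma,c)$ with $c\notin S$, writing $m=c_1-c_2$,
$$\nabla D_3^S\ \ge\ q^{\,c_3-(c_1+c_2+1)/2}\Big[(q^{1/2}+q^{-1/2})\phi(m)-\chi_+\phi(m+1)-\chi_-\phi(m-1)\Big], \tag{7}$$
with equality if $S=\emptyset$. Here, with $w=c+e_1-e_2$, the number $\chi_+\in\{0,1\}$ indicates that one of the following two mutually exclusive conditions holds:

(i) $c+e_1\in P$ and $w\notin P\setminus\sigma$;

(ii) $c-e_2\in P$ and $w\notin\sigma$.

The number $\chi_-$ is defined in the same way with $e_1$ and $e_2$ exchanged.

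*Proof.* If $c+e_1$ and $c-e_2$ both lie in $P$, then $w\in P$ by (R). So (i) and (ii) are mutually exclusive.

Let $\rho_i(y,y')$ be the indicator that at most one cube of line $i$ with level in $(y,y']$ lies in $S$. For $y\in[\alpha_i,\beta_i]$, the ideal obtained from $\sigma$ by changing $x_i$ to $y$ has probability $q^{y-x_i}\mu(\sigma)$, and $q^{y-x_i}\Phi_i(x_i)=\Phi_i(y)$. Collecting the coefficient of $f(\sigma)$ therefore gives $\mathcal T_3^S(f)=\mu(fD_3^S)$, where
$$D_3^S(\sigma)=\sum_i\Big[\sum_{\alpha_i\le y<x_i}\rho_i(y,x_i)\Phi_i(y)-\sum_{x_i<y\le\beta_i}\rho_i(x_i,y)\Phi_i(y)\Big].$$
Taking $f=1$ shows that $\mu(D_3^S)=0$.

Now add a cube $c\notin S$ at level $k=c_3$ of line $i$. Since $c\notin S$, the indicators attached to $y\notin\{k-1,k\}$ do not change. So the $i$-th bracket increases by exactly $\Phi_i(k-1)+\Phi_i(k)$. This is the first term of (7).

The bracket of another line $j$ changes only if $\alpha_j$ or $\beta_j$ changes. By (3), any such change is from $k-1$ to $k$. Among lines whose first two coordinates have difference $m+1$, there are two possibilities.

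* $\beta_j$ increases, where $j$ contains $c+e_1$. This happens exactly in case (i). The bracket decreases by $\rho_j(x_j,k)\Phi_j(k)$.
* $\alpha_j$ increases, where $j$ contains $c-e_2$. This happens exactly in case (ii). The bracket decreases by $\rho_j(k-1,x_j)\Phi_j(k-1)$.

In both cases the value of $\Phi_j$ that appears is $\phi(m+1)q^{k-(c_1+c_2+1)/2}$. Also $\rho_j\le1$, with equality if $S=\emptyset$. Lines with difference $m-1$ are treated symmetrically, and no other line is affected. ∎

Adding the cubes of a tower one at a time writes a move as a path of edges. An edge $(\sigma,c)$ lies on exactly $(u_d+1)(v_d+1)=O(N^2)$ $d$-moves. All exponents of $q$ involved are $O(N)$, so each of these moves has weight
$$e^{O(\lambda N)}\,\phi_d(c)\,\mu(\sigma). \tag{8}$$

Put $L=\lceil30\log_2N\rceil$. Call a set of edges *negligible* if the sum of $\mu(\sigma)$ over it is at most $2N^32^{-L}$. By (8), the moves through a negligible set have total weight $O(N^72^{-L})=O(N^{-20})$.

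Until Section 7 we take $\phi(m)=3N^2-m^2$, which lies in $[N^2,3N^2]$ for $|m|\le N+1$. We abbreviate $\mathcal C_d=\mathcal T_d^{S_d}$.

**Lemma 6.** Let $f:\Omega\to[0,1]$ be increasing.

(a) $N^2\mathcal I(f)\lesssim\mathcal C_d(f)\lesssim N^2L^2\mathcal I(f)+N^{-20}$.

(b) If $f$ depends only on $\sigma\cap\bigcup_{d'\ne d}S_{d'}$, then $\mathcal T_d(f)\lesssim N^2L^2\mathcal I(f)+N^{-20}$.

*Proof.* (a) Moves of length one are always admissible. With (8), this gives the lower bound.

Each edge lies on $O(L^2)$ moves of length at most $2L+1$. So these moves contribute $O(N^2L^2\mathcal I(f))$.

A longer tower contains two cubes that each have at least $L$ cubes of the tower on both sides. If the move is admissible, one of these two cubes is outside $S_d$. So the move passes through an edge with $c\notin S_d$ and $\min(u_d,v_d)\ge L$. Such edges form a negligible set by (5).

(b) Here $\nabla f(\sigma,c)=0$ unless $c\in S_{d'}$ for some $d'\ne d$. Among edges with such a cube $c$, those with $\max(u_d,v_d)\ge L$ form a negligible set by (6). Each of the others lies on at most $L^2$ $d$-moves. ∎

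## 5. The covariance inequality

Let $P_0$ be an $N$-region, let $F$ be an ideal of $P_0$, and let $P=P_0\setminus F$. Then $P$ is an $N$-region, because in (R) the cube $c+e_{d'}$ cannot lie in $F$ when $c\notin F$. The map $\sigma\mapsto\sigma\cup F$ identifies $\Omega(P)$ with the ideals of $P_0$ that contain $F$.

Let $\partial F$ be the set of maximal cubes of $F$. For $z\in\partial F$, define
$$E_z=\{\sigma:\ z+e_d\notin\sigma\text{ for }d=1,2,3\},\qquad Z=-\sum_{z\in\partial F}1_{E_z}.$$
Thus $E_z$ is the event that $z$ could be removed if the floor $F$ were absent. The function $Z$ is increasing.

**Proposition 7.** There is an absolute constant $C_0\ge1$ such that the following holds with $M=C_0\log^4N$. For all $P_0$ and $F$ as above, all $0\le\lambda\le1/N$, and all increasing $f:\Omega(P)\to[0,1]$,
$$N^{-2}\operatorname{Cov}(f,V)+\operatorname{Cov}(f,Z)\le M\big(\mathcal I(f)+N^{-20}\big). \tag{9}$$
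Both covariances are nonnegative.

*Proof.* Nonnegativity is the FKG inequality. Put $G=V+N^2Z$.

*Step 1: any two directions dominate $G$.* For an edge $(\sigma,c)$, let $\xi_d$ be the indicator that $c-e_d\in\partial F$ and $\sigma\in E_{c-e_d}$. Then
$$\nabla G=1+N^2(\xi_1+\xi_2+\xi_3).$$

Suppose $\xi_2=1$, and let $z=c-e_2$. Condition (ii) of Lemma 5 fails because $z\notin P$. If $c+e_1\in P$, then $w=z+e_1$ lies in $P_0$ by (R). It is not in $F$, since $z$ is maximal, and it is not in $\sigma$, since $\sigma\in E_z$. So (i) fails too, and $\chi_+=0$. Similarly, $\xi_1=1$ implies $\chi_-=0$.

Since $2\phi(m)-\phi(m+1)-\phi(m-1)=2$ and $\phi(m\pm1)\ge N^2$, inequality (7) gives
$$\nabla D_3^S\ge e^{-2}\big[2+N^2(\xi_1+\xi_2)\big]\qquad\text{for }c\notin S.$$
The analogous bounds hold in the other directions.

Let $d\ne d'$, and let $S,S'\subseteq R\subseteq P$. Then both $D_d^S$ and $e^2(D_d^S+D_{d'}^{S'})-G$ have nonnegative gradient on edges with $c\notin R$. By (F2), for every increasing $f$,
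$$\mathcal T_d^S(f_R)\le\mathcal T_d^S(f), \tag{10}$$
$$\operatorname{Cov}(f-f_R,G)\le e^2\big[\mathcal T_d^S(f)+\mathcal T_{d'}^{S'}(f)\big]. \tag{11}$$
In (11) we dropped the terms $-\mathcal T_d^S(f_R)$ and $-\mathcal T_{d'}^{S'}(f_R)$, which are nonpositive by (F1).

*Step 2: two conditional expectations.* Put
$$g=f_{S_2\cup S_3},\qquad h=g_{S_1\cup S_3}.$$
Both functions are increasing with values in $[0,1]$. Write $f=(f-g)+(g-h)+h$. Apply (11) to the three terms, with $R=S_2\cup S_3$, $R=S_1\cup S_3$ and $R=\emptyset$ respectively. This gives
$$e^{-2}\operatorname{Cov}(f,G)\le\mathcal C_2(f)+\mathcal C_3(f)+\mathcal C_1(g)+\mathcal C_3(g)+\mathcal T_1(h)+\mathcal T_2(h).$$

By (10) with $S=\emptyset$, we have $\mathcal T_1(h)\le\mathcal T_1(g)$. Lemma 6(b) applies to $\mathcal T_1(g)$ and to $\mathcal T_2(h)$. Lemma 6(a) applies to the other four terms. Hence
$$\operatorname{Cov}(f,G)\lesssim N^2L^2\big[\mathcal I(f)+\mathcal I(g)+\mathcal I(h)\big]+N^{-20}. \tag{12}$$

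Both conditioning sets contain $S_3$. So (10) gives $\mathcal C_3(h)\le\mathcal C_3(g)\le\mathcal C_3(f)$. Using both halves of Lemma 6(a),
$$N^2\big[\mathcal I(g)+\mathcal I(h)\big]\lesssim\mathcal C_3(f)\lesssim N^2L^2\mathcal I(f)+N^{-20}.$$
Substituting this into (12) proves (9). ∎

## 6. Proof of Theorem 1

Let $\mathcal L$ be the generator of the dynamics on $\Omega(P_0)$, and let $H_t=e^{t\mathcal L}$. Give each cube two rate-one Poisson clocks, one for attempted additions and one for attempted removals. Using the same clocks for all initial states preserves inclusion. In particular, $H_t$ preserves the class $\mathcal F$ of increasing functions $\Omega(P_0)\to[0,1]$.

Let $\mu_{F,\lambda}$ be the probability measure proportional to $e^{\lambda|\sigma|}$ on ideals containing $F$. Put $\pi_\lambda=\mu_{\emptyset,\lambda}$. Pairing the two directions of each edge gives
$$-\mu_{F,\lambda}(\mathcal Lf)=(q-1)\mathcal I(f)+\sum_{z\in\partial F}B_z(f), \tag{13}$$
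where
$$B_z(f)=\mu_{F,\lambda}\big[1_{E_z}(\sigma)\,(f(\sigma)-f(\sigma-z))\big].$$
Here and below, $\mathcal I$ and $\operatorname{Cov}$ refer to the measure $\mu_{F,\lambda}$ under consideration.

In particular, take $F=\emptyset$, $\lambda(t)=\lambda(0)e^{-\gamma t}$ and $f_t=H_{T-t}f$. Then
$$\frac d{dt}\pi_{\lambda(t)}(f_t)=(e^{\lambda(t)}-1)\,\mathcal I(f_t)-\gamma\lambda(t)\operatorname{Cov}(f_t,V). \tag{14}$$

**Lemma 8 (lowering the floor).** Let $T_1=40MN^2$. For every $f\in\mathcal F$,
$$H_{T_1}f(P_0)\le\pi_{1/N}(f)+O(N^{-10}).$$

*Proof.* Fix $\lambda=1/N$ and write $\mu_F=\mu_{F,\lambda}$. Let $z\in\partial F$. The ideals that contain $F-z$ but not $z$ are exactly the sets $\sigma-z$ with $\sigma\supseteq F$ and $\sigma\in E_z$. Hence, for $g\in\mathcal F$,
$$\mu_F(g)-\mu_{F-z}(g)=\frac{\operatorname{Cov}(g,-1_{E_z})+B_z(g)}{q+\mu_F(E_z)}\le\operatorname{Cov}(g,-1_{E_z})+B_z(g). \tag{15}$$
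The inequality holds because both terms of the numerator are nonnegative and the denominator is at least $1$.

Let $(F_t)$ be the Markov chain that starts at $F_0=P_0$ and deletes each maximal cube at rate $\theta=1/(NM)\le1$. Set $f_t=H_{T_1-t}f$ and $\Psi(t)=\mathbb E[\mu_{F_t}(f_t)]$. By (13) and (15), and then by Proposition 7,
$$\Psi'(t)\ge\mathbb E\Big[\tfrac1N\,\mathcal I(f_t)-\theta\operatorname{Cov}(f_t,Z)+(1-\theta)\sum_{z\in\partial F_t}B_z(f_t)\Big]\ge-N^{-21}.$$
Since $\Psi(0)=H_{T_1}f(P_0)$, we obtain
$$H_{T_1}f(P_0)\le\pi_{1/N}(f)+\mathbb P(F_{T_1}\ne\emptyset)+T_1N^{-21}.$$

Each cube is deleted an independent $\mathrm{Exp}(\theta)$ time after it becomes maximal. So the extinction time of $F_t$ is the largest sum of these waiting times along a monotone path. There are at most $N^33^{6N+1}$ such paths, each with at most $6N+1$ cubes. The exponential Markov inequality with parameter $\theta/2$ gives
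$$\mathbb P(F_{T_1}\ne\emptyset)\le N^3\,6^{6N+1}e^{-\theta T_1/2}=N^3\,6^{6N+1}e^{-20N}=O(N^{-10}).\qquad∎$$

**Lemma 9 (lowering the tilt).** Let $1\le M'\lesssim\log^4N$. Suppose that on both $P_0$ and $-P_0$, under $\pi_\lambda$,
$$\operatorname{Cov}(f,V)\le M'N^2\big(\mathcal I(f)+N^{-20}\big) \tag{16}$$
for all $0\le\lambda\le1/N$ and all increasing $f$ with values in $[0,1]$. Put $T=40MN^2+13M'N^2\log N$. If $N$ exceeds an absolute constant, then $t_{\rm mix}\le T$ and $t_{\rm rel}\le T/\log N$.

*Proof.* Apply (14) on the interval $[0,T_2]$, with $T_2=13M'N^2\log N$, $\lambda(0)=1/N$ and $\gamma=1/(M'N^2)$. By (16), the derivative is at least $-N^{-21}$. Also $\lambda(T_2)=N^{-14}$ and $0\le V\le N^3$, so $\pi_{\lambda(T_2)}\le e^{N^{-11}}\pi$ pointwise. Hence, for $f\in\mathcal F$,
$$\pi_{1/N}(H_{T_2}f)\le\pi(f)+O(N^{-10}).$$

Applying Lemma 8 to $H_{T_2}f$ gives $H_Tf(P_0)\le\pi(f)+O(N^{-10})$. By reflection, $H_Tf(\emptyset)\ge\pi(f)-O(N^{-10})$. Taking $f=V/N^3$, we get
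$$H_TV(P_0)-H_TV(\emptyset)=O(N^{-7}).$$

In the monotone coupling, the left side bounds the probability that the two extremal trajectories differ at time $T$. All other trajectories lie between these two, so $\Delta(T)=O(N^{-7})$. The lemma follows from this and the standard inequality $e^{-T/t_{\rm rel}}\le2\Delta(T)$ (see [LP]). ∎

*Proof of Theorem 1.* By Lemma 3, it suffices to treat $N$-regions. We may assume $N$ is large, since an $N$-region is also an $N'$-region for every $N'\ge N$. Proposition 7 gives (16) with $M'=M$, and Lemma 9 completes the proof. ∎

## 7. Proof of Theorem 2

Let $P=\prod_d\{1,\dots,a_d\}$ and $\mu=\pi_\lambda$, with $0\le\lambda\le1/N$ and $N$ large. In direction $3$ we now take
$$\phi(m)=(a_1-m)(a_2+m),$$
and we make the corresponding cyclic choices in the other directions. Then $0<\phi_d(c)\le N^2$ on $P$.

In Lemma 5 we have $\chi_+=1$ unless $(c_1,c_2)=(a_1,1)$, and in that case $\phi(m+1)=0$. Likewise $\chi_-=1$ unless $(c_1,c_2)=(1,a_2)$, and in that case $\phi(m-1)=0$. So the equality case of (7) reads
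$$\nabla D_3^\emptyset=q^{\,c_3-(c_1+c_2+1)/2}\big[2+(q^{1/2}+q^{-1/2}-2)\phi(m)\big]=2e^{O(\lambda N)}.$$
By FKG and (8), for every increasing $f$ and each direction $d$,
$$\operatorname{Cov}(f,V)=\tfrac12e^{O(\lambda N)}\mathcal T_d(f)=\tfrac12e^{O(\lambda N)}\sum_{(\sigma,c)}\mu(\sigma)\,\phi_d(c)(u_d+1)(v_d+1)\,\nabla f(\sigma,c). \tag{17}$$

### (a) Upper bound

Fix $c\in S_3$. Apply (17) to $f=1_{\{c\in\sigma\}}$ in directions $3$ and $1$, and then use (6). For an absolute constant $C_1$, this gives
$$\phi_3(c)\,\mu_c\big[(u_3+1)(v_3+1)\big]\le e^{O(1)}\phi_1(c)\,\mu_c\big[(u_1+1)(v_1+1)\big]\le C_1N^2 .$$

For every $c\in P$, define
$$\kappa(c)=\Big\lceil\big(2C_1N^2/\phi_3(c)\big)^{1/2}\Big\rceil .$$
This is constant along $3$-lines, and $\phi_3\kappa^2\lesssim N^2$.

We have $\mu_c(\min(u_3,v_3)\ge\kappa)\le\frac12$ for every $c\in P$. This follows from Markov's inequality if $c\in S_3$, and from (5) otherwise. So at least one of $\mu_c(u_3\ge\kappa)$ and $\mu_c(v_3\ge\kappa)$ is at most $3/4$. By Lemma 4,
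$$\mu_c\big(\min(u_3,v_3)\ge3L\kappa\big)\le(3/4)^{3L}\le2^{-L}.$$

Thus the $3$-moves of length greater than $6L\kappa$ pass through a negligible set of edges. An edge lies on at most $(6L\kappa)^2$ of the remaining $3$-moves. For increasing $f$ with values in $[0,1]$, we conclude that
$$\operatorname{Cov}(f,V)\lesssim\mathcal T_3(f)\lesssim N^2L^2\mathcal I(f)+N^{-20}.$$
So (16) holds on $P$ with $M'=O(\log^2N)$. It also holds on $-P$, which is a translate of $P$. Lemma 9 now applies with $T=O(N^2\log^4N)$, and proves (a).

### (b) Lower bound

Here constants may depend on $\varepsilon$. Let $A=\min(a_1a_2,a_2a_3,a_3a_1)$.

The functions $\phi_d$ extend to nonnegative concave functions on the real box $\prod_d[0,a_d]$. At each vertex of this box, some two coordinates $d',d''$ are both minimal or both maximal. For the third index $d$ we then have $\phi_d=a_{d'}a_{d''}$. By concavity, $\phi_1+\phi_2+\phi_3\ge A$ on $P$. Averaging (17) over $d$ gives, for increasing $f$,
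$$\operatorname{Cov}(f,V)\ge\tfrac16e^{-O(\lambda N)}A\,\mathcal I(f).$$

Let $\lambda(0)=1/(N\log N)$. By the last inequality, there is $\gamma=(6+o(1))/A$ for which the derivative in (14) is nonpositive for all increasing $f$. Therefore
$$H_Tf(P)\ge\pi_{\lambda(0)}(H_Tf)\ge\pi_{\lambda(T)}(f). \tag{18}$$
Choose $T$ so that $\lambda(T)=N^{-2}\log N$. That is,
$$T=\gamma^{-1}(\log N-2\log\log N)=\left(\tfrac16-o(1)\right)A\log N .$$

It remains to distinguish $\pi_{\lambda(T)}$ from $\pi$. MacMahon's formula [S, §7.21] states that
$$\sum_{\sigma}q^{|\sigma|}=\prod_{i=1}^{a_1}\prod_{j=1}^{a_2}\frac{q^{a_3+i+j-1}-1}{q^{i+j-1}-1}.$$
The second $\lambda$-derivative of its logarithm is $\operatorname{Var}_{\pi_\lambda}(V)$. Since
$$\frac{d^2}{d\lambda^2}\log\frac{e^{\lambda m}-1}{\lambda m}=\frac{m^2}{12}+O(\lambda^2m^4),$$
we have, uniformly in $0\le\lambda\le\lambda(0)$,
$$\operatorname{Var}_{\pi_\lambda}(V)=\frac{a_1a_2a_3(a_1+a_2+a_3)}{12}+O(\lambda^2N^6)\asymp N^4 .$$

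As $\frac d{d\lambda}\pi_\lambda(V)=\operatorname{Var}_{\pi_\lambda}(V)$, the means of $V$ under $\pi_{\lambda(T)}$ and $\pi$ differ by order $N^2\log N$. Both standard deviations are of order $N^2$.

Let $f$ be the indicator that $V$ exceeds the midpoint of the two means. By Chebyshev's inequality, $\pi(f)=o(1)$ and $\pi_{\lambda(T)}(f)=1-o(1)$. By (18), $\Delta(T)=1-o(1)$. Hence $t_{\rm mix}\ge T$ for large $N$. ∎
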